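# Maximum likelihood thresholds and generic rigidity up to a constant factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the maximum likelihood threshold of every graph up to an absolute constant factor, in terms of two cut conditions. This gives a randomized polynomial-time constant-factor approximation algorithm. The main step is a combinatorial characterization of generic rigidity that is tight up to a constant factor in the dimension. We also find the asymptotic threshold of the random graph $G(m,q)$ for all $q\gg(\log m)/m$, proving a conjecture of Krivelevich, Lew and Michaeli.

## 1. Introduction

Let $G=(V,E)$ be a simple graph with $m$ vertices. Its *maximum likelihood threshold* $\operatorname{mlt}(G)$ is the least number of samples for which the maximum likelihood estimate in the Gaussian graphical model of $G$ exists almost surely.

Write $r_d$ for rank in the generic $d$-dimensional rigidity matroid, with $r_0=0$. For $d<m$, the graph is *$d$-rigid* if $r_d(G)=dm-\binom{d+1}2$. Let $\operatorname{rig}(G)$ be the largest such $d$.

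### Previous results

Uhler [U] and Gross and Sullivant [GS] proved the upper bound, and Bernstein et al. [B+] the lower bound, in
$$\operatorname{grn}^*(G)+2\le \operatorname{mlt}(G)\le \operatorname{gcr}(G)\qquad(E\neq\emptyset).\tag{1}$$
Here $\operatorname{gcr}(G)=1+\min\{d:r_d(G)=|E|\}$. The number $\operatorname{grn}^*(G)$ is the largest $d$ such that $G$ has a globally $d$-rigid subgraph on at least $d+2$ vertices, or $0$ if there is none.

The upper bound can be quadratically too large. Blekherman and Sinn [BS] showed that $K_{t,t}$ has $\operatorname{mlt}=\Theta(\sqrt t)$ and $\operatorname{gcr}=\Theta(t)$. To my knowledge, no combinatorial or efficiently computable quantity was known to approximate $\operatorname{mlt}$ within a constant factor, and neither was the lower bound in (1).

Rigidity has a similar quadratic gap. A $d$-rigid graph is $d$-connected, and Villányi [V] proved that $d(d+1)$-connected graphs are $d$-rigid. Rigidity in dimension linear in the degree was known for special classes, including graphs of very high minimum degree [JLV], random graphs [KLM3] and spectral expanders [KLM4].

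### New results

Write $e(A)$ for the number of edges inside $A$, and $e(A,B)$ for the number between $A$ and $B$.

**Definition.** Let $k\ge1$ be an integer. A graph is *$k$-robust* if it has more than $2k$ vertices and every partition $V=A\sqcup X\sqcup B$ with $|X|\le k$ (parts may be empty) satisfies

- **(R1)** $\ e(A,B)\ge k\min(|A|,|B|,k)$;
- **(R2)** $\ e(A)+e(B)+|A|+|B|\ge k^2$.

A $k$-robust graph is $k'$-robust for $1\le k'\le k$. Let $\operatorname{rob}(G)$ be the largest $k$ for which $G$ is $k$-robust, or $0$ if there is none. Let $\operatorname{rob}^*(G)$ be the maximum of $\operatorname{rob}$ over all subgraphs of $G$.

**Theorem 1.**

(a) Every $25(d+1)$-robust graph is $d$-rigid.

(b) Every $d$-rigid graph with $d+1\ge4k$ is $k$-robust.

Thus $\lfloor\operatorname{rob}(G)/25\rfloor\le\operatorname{rig}(G)+1\le4\operatorname{rob}(G)+3$ for every graph $G$.

So, up to a constant factor in the dimension, there are only two obstructions to rigidity: having a small mixed cut, and being small and nearly bipartite.

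**Theorem 2.** There is a graph parameter $\nu$, computable in randomized polynomial time, such that every graph with an edge satisfies
$$\Big\lfloor\frac{\operatorname{rob}^*(G)}{25}\Big\rfloor\le\operatorname{grn}^*(G)+2\le\operatorname{mlt}(G)\le\nu(G)\le16\,(\operatorname{rob}^*(G)+1).$$
In particular, $\operatorname{mlt}\le\nu\le400(\operatorname{mlt}+1)$, and the lower bound in (1) is always tight up to a constant factor.

**Theorem 3.** Let $G\sim G(m,q)$ with $qm/\log m\to\infty$. With high probability, each of $\operatorname{rig}(G)$, $\operatorname{mlt}(G)$ and $\operatorname{gcr}(G)$ equals
$$(1+o(1))\,(1-\sqrt{1-q})\,m.$$

The statement about $\operatorname{rig}$ was conjectured in [KLM1]. It was known for $q=o(m^{-1/2})$ [PP], and otherwise up to a constant factor [JLV, KLM3].

The main new tool is Lemma 5, which compares consecutive dimensions. The random vertex ordering in Section 4 is Villányi's idea [V], and concavity as in Lemma 4 was used in [JLV]. The bipartite obstruction goes back to Bolker and Roth [BR].

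The constants are not optimized, and Theorem 1(a) goes beyond [V] only for large $d$. The exact characterization of $3$-rigidity and the complexity of computing $\operatorname{mlt}$ exactly are not settled here.

## 2. Preliminaries

Let $H$ be a graph on $V$, possibly with loops. Let $p\in(\mathbb R^n)^V$, which we also view as an $n\times V$ matrix. Unless stated otherwise, $p$ is *generic*: its coordinates are algebraically independent.

An *$n$-flex* of $H$ is a vector $w\in(\mathbb R^n)^V$ satisfying
$$\langle w_u,p_v\rangle+\langle p_u,w_v\rangle=0\tag{2}$$
for every edge or loop $uv$ of $H$. Let $\rho_n(H)$ be the rank of this linear system. The flexes $w_u=Tp_u$ with $T$ skew-symmetric are *trivial*. They satisfy (2) for all pairs $u,v$.

A *stress* is a symmetric matrix $\Omega$, supported on the edges and loops of $H$, with $p\,\Omega=0$. Stresses correspond to the linear dependencies among the equations (2), so they form a space of dimension $|E(H)|-\rho_n(H)$.

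Let $G^\circ$ be $G$ with a loop added at each vertex. Besides (1), we use the following results.

- **(F1)** [GS, Theorem 2.4] $\rho_{d+1}(G^\circ)=m+r_d(G)$. Hence, for $d<m$, the graph $G$ is $d$-rigid if and only if all $(d+1)$-flexes of $G^\circ$ are trivial.
- **(F2)** [B+] If $G^\circ$ has no nonzero positive semidefinite stress at any generic $p\in(\mathbb R^n)^V$, then $\operatorname{mlt}(G)\le n$.
- **(F3)** [J] Every $(d+1)$-rigid graph is globally $d$-rigid.
- **(F4)** [W1] Adding a vertex adjacent to all of $V$ gives a graph $\hat G$ with $r_d(\hat G)=r_{d-1}(G)+m$.

For $S\subseteq V$, let $H+S$ be $H$ with one new loopless vertex whose neighbourhood is $S$. Put
$$z_n(S)=\rho_n(H+S)-\rho_n(H).$$
This is the rank function of a matroid on $V$, in which all sets of size at most $n$ are independent. If the new vertex is at the generic point $\xi$, then
$$z_n(S)=\dim\big\{(\langle \xi,w_u\rangle+\langle y,p_u\rangle)_{u\in S}\ :\ w\text{ an $n$-flex of }H,\ y\in\mathbb R^n\big\}.$$

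Call $S$ *$n$-linear* if $z_n(S)=n$. In that case, for any flex $w$, the function $u\mapsto\langle\xi,w_u\rangle$ on $S$ is linear in $p_u$. This holds for generic $\xi$, hence for all $\xi$. So on an $n$-linear set every $n$-flex has the form $w_u=Mp_u$ for a unique matrix $M$.

**Lemma 4.** Let $r$ be a matroid rank function and let $S'\subseteq S$. Let $f(i)$ be the expected rank of the union of $S'$ with a uniformly random $i$-subset of $S\setminus S'$. Then $f$ is concave.

*Proof.* Order $S\setminus S'$ at random. Then $f(i+1)-f(i)$ is the probability that the last element is not spanned by $S'$ and the first $i$ elements. This is nonincreasing in $i$. ∎

## 3. Three algebraic lemmas

### Dropping the dimension

**Lemma 5.** Let $n\ge2$ and $z_n(S)<|S|$. Then $z_{n-1}(S)\le z_n(S)-1$. If equality holds, then $S$ has an $n$-linear subset $S_0$ with $|S_0|>n$ and $|S\setminus S_0|=z_n(S)-n$.

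*Proof.* We work over $\mathbb C$, which does not change generic ranks. Invertible linear maps of the configuration preserve stresses, so we may place the new vertex at the first standard basis vector $e_1$. Describe the rest of the configuration by its rows $x=(x_1,\dots,x_n)$, where $x_i\in\mathbb C^V$.

Let $\mathcal U_n$ be the nonempty Zariski open set of those $x$ at which both $H$ and $H+S$ have their generic rank. For $x\in\mathcal U_n$, let $R(x)\subseteq\mathbb C^S\subseteq\mathbb C^V$ be the space of rows, indexed by the new vertex, of stresses of $H+S$. The stresses for which this row vanishes are the stresses of $H$. So the spaces $R(x)$ form a vector bundle over $\mathcal U_n$ of rank $s_n=|S|-z_n(S)>0$. Each $\omega\in R(x)$ satisfies $\omega\cdot x_i=0$ for all $i$.

Put $x'=(x_1,\dots,x_{n-1})$. A stress at $x$ is also a stress at $x'$. So, whenever $x'\in\mathcal U_{n-1}$,
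$$0\ne R(x)\subseteq R(x')\cap x_n^\perp.$$
Taking $x$ generic gives $s_n\le s_{n-1}-1$, which is the first claim.

Suppose equality holds, and consider the Zariski closures
$$I=\overline{\{(x,\omega):x\in\mathcal U_n,\ \omega\in R(x)\}},$$
$$J=\overline{\{(x,\omega):x'\in\mathcal U_{n-1},\ 0\ne\omega\in R(x'),\ \omega\cdot x_n=0\}}.$$
Both are irreducible, of dimensions $n|V|+s_n$ and $n|V|+s_{n-1}-1$. Since $I\subseteq J$, we get $I=J$. Also, the fibre of $I$ over $x\in\mathcal U_n$ is exactly $R(x)$.

The following maps preserve $I$:

1. permuting $x_2,\dots,x_n$, or adding $x_2$ to $x_1$, since these are linear maps fixing $e_1$;
2. rescaling $p_u\mapsto t_up_u$ and $\omega_u\mapsto\omega_u/t_u$, where $t_u\neq0$ for $u\in V$;
3. replacing $x_n$ by $x_n+A\omega$ with $A$ skew-symmetric, since this preserves $J$.

Let $(x,\omega)\in I$ with $\omega\neq0$. As $A$ varies, $A\omega$ ranges over all of $\omega^\perp$. So maps 1 and 3 let us replace each of $x_2,\dots,x_n$ by any vector of $\omega^\perp$. We can also replace $x_1$ by any $y\in\omega^\perp$: first make $x_2=y-x_1$, then add it to $x_1$. Using map 2 as well, we conclude that $I$ contains every pair $(\tilde x,\tilde\omega)$ such that $\tilde\omega$ has the same support as $\omega$ and is orthogonal to all $\tilde x_i$.

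Now fix a generic $x$, and choose $\omega\in R(x)$ whose support $S_0$ is the union of all supports in $R(x)$. Let $D$ be the space of linear dependencies among $(p_u)_{u\in S_0}$. Then $R(x)\subseteq D$. By the previous paragraph, $R(x)$ contains every element of $D$ with support exactly $S_0$. These elements are dense in $D$, so $R(x)=D$.

Hence $s_n=|S_0|-n$, which gives $|S_0|>n$ and $|S\setminus S_0|=z_n(S)-n$. Finally, $H+S_0$ and $H+S$ have the same stresses, so $z_n(S_0)=|S_0|-s_n=n$. ∎

**Corollary 6.** Let $n=2j-1$ and $|S|\ge3j$. If $c=z_n(S)-n<j$, then $S$ has a $j$-linear subset $S_0$ with $|S\setminus S_0|\le c$.

*Proof.* Put $c_i=z_i(S)-i$. By Lemma 5, $S$ is dependent in all dimensions up to $n$, and
$$0\le c_j\le\dots\le c_{2j-1}=c\le j-1.$$
If $c_j=0$, take $S_0=S$. Otherwise $c_{i-1}=c_i$ for some $j<i\le n$. Lemma 5 then gives an $i$-linear set $S_0$ with $|S_0|>i$ and $|S\setminus S_0|=c_i\le c$. Applying the inequality of Lemma 5 repeatedly to $S_0$ gives $z_j(S_0)=j$. ∎

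### Overlaps of linear pieces

The next lemma is a form of Whiteley's theorem on scene analysis [W2]. We include a proof.

**Lemma 7.** Let $p\in(\mathbb R^j)^V$ be generic and let $V_1,\dots,V_t\subseteq V$. Suppose that distinct vectors $a_1,\dots,a_t\in\mathbb R^j$ satisfy
$$\langle a_i-a_l,p_u\rangle=0\qquad\text{for all }i,l\text{ and all }u\in V_i\cap V_l.\tag{3}$$
Then $\sum_i|V_i|\le|V|+jt$.

*Proof.* Suppose not. For each $i$ with $|V_i|>j$, create $|V_i|-j$ rows labelled $i$. For a set $\mathcal R$ of rows, let $U(\mathcal R)$ be the union of the sets $V_i$ over its labels.

There are more than $|V|$ rows, so there is a minimal nonempty $\mathcal R$ with $|\mathcal R|>|U(\mathcal R)|-j$. It has at least two labels. Put $U=U(\mathcal R)$, and delete one row to get $\mathcal R'$. By minimality, every nonempty $\mathcal A\subseteq\mathcal R'$ has $|U(\mathcal A)|\ge|\mathcal A|+j$. It follows that $|\mathcal R'|=|U|-j$.

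Let $\Lambda$ be the $\mathcal R'\times U$ matrix in which a row labelled $i$ has generic entries on $V_i$ and zeros elsewhere. By Hall's theorem, all maximal minors of $\Lambda$ are nonzero. So $\ker\Lambda$ is the row space of a configuration $p'\in(\mathbb R^j)^U$ in which any $j$ vectors are independent.

Consider the linear system (3) at $p'$, restricted to the labels of $\mathcal R$. A solution defines a function on $U$ by $u\mapsto\langle a_i,p'_u\rangle$ for $u\in V_i$. This function lies in $\ker\Lambda$, so it equals $\langle a,p'_u\rangle$ for a single vector $a$. Hence every $a_i$ equals $a$.

The rank of the system at the generic $p$ is at least its rank at $p'$. So at $p$ it also has only constant solutions, a contradiction. ∎

### Interpolation by quadratic forms

**Lemma 8.** Let $F$ be a set of at most $\binom{n+1}2$ edges and loops, such that each vertex lies in at most $(n+1)/4$ of them. For generic $p\in(\mathbb R^n)^V$, the linear forms $Q\mapsto p_u^{\mathsf T}Qp_v$, $uv\in F$, on symmetric $n\times n$ matrices are linearly independent.

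*Proof.* Work over $\mathbb C$. A dependency is a nonzero symmetric matrix $\mu$, supported on $F$, with $p\mu p^{\mathsf T}=0$. Fix its rank $r\ge1$, and put
$$h=\min(n,r/2)\,(n+1)/2.$$

A symmetric matrix of rank $r$ has a nonsingular principal $r\times r$ submatrix, and is determined by the corresponding $r$ rows. So the rank $r$ symmetric matrices supported on $F$ form a set of dimension at most $\min(|F|,r(n+1)/4)\le h$. Up to scaling, the dimension is at most $h-1$.

It therefore suffices to show that $\{p:p\mu p^{\mathsf T}=0\}$ has codimension at least $h$ for each such $\mu$. After a change of basis, the condition says that the rows of an $n\times r$ matrix span a totally isotropic subspace of a nondegenerate form on $\mathbb C^r$. Let $s\le\min(n,r/2)$ be the dimension of that subspace. The totally isotropic $s$-spaces form a variety of dimension $s(r-s)-\binom{s+1}2$. With $a=r-2s$ and $b=n-s$, the corresponding matrices have codimension
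$$(n-s)(r-s)+\binom{s+1}2=\frac{s(n+1)}2+b\Big(a+\frac s2\Big).$$
Since $n+1=s+b+1$, the last term is at least $\min(b,a/2)(n+1)/2$. This is trivial for $b=0$, and otherwise follows from $b+1\le2b$. The codimension is therefore at least $h$. ∎

## 4. Flexes of well-connected graphs

A graph with more than $2k$ vertices that satisfies (R1) has minimum degree at least $2k$. To see this, take $A=\{v\}$ and let $X$ consist of $\min(k,\deg v)$ neighbours of $v$.

**Proposition 9.** Let $k\ge25j$. Let $G$ be a simple graph with more than $2k$ vertices that satisfies (R1). Then there is a partition $V=A\sqcup B$ such that every $j$-flex of $G$ has the form
$$w_u=Mp_u\quad(u\in A),\qquad w_u=-M^{\mathsf T}p_u\quad(u\in B)$$
for some matrix $M$.

*Proof.* Fix a generic $p\in(\mathbb R^j)^V$, and let $\mathcal F$ be the space of $j$-flexes of $G$. Let $\Gamma\supseteq G$ be the simple graph of all pairs $u\ne v$ for which (2) holds throughout $\mathcal F$. It has the same $j$-flexes as $G$. Neighbourhoods $N(v)$ and the functions $z_i$ below refer to $\Gamma$.

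A *type* is a linear map $M:\mathcal F\to\mathbb R^{j\times j}$. Put $M^*=-M^{\mathsf T}$ and
$$V_M=\{u: w_u=M(w)p_u\text{ for all }w\in\mathcal F\}.$$
For $u\in V_M$, equation (2) reads $\langle p_u,\,w_v-M^*(w)p_v\rangle=0$. This gives two facts:

- (i) a vertex with at least $j$ neighbours in $V_M$ lies in $V_{M^*}$;
- (ii) each $v\in V_{M^*}$ is adjacent in $\Gamma$ to all of $V_M\setminus\{v\}$.

We must find a type $M$ with $V_M\cup V_{M^*}=V$.

**Step 1: good and bad vertices.** Put $n=2j-1$ and
$$c_v=\min\big(j,\ z_n(N(v))-n\big)\ge0.$$
Call $v$ *good* if $c_v<j$, and *bad* otherwise.

Every $j$-linear set lies in some $V_M$. So Corollary 6 gives, for each good $v$, a type $M_v$ with
$$|N(v)\setminus V_{M_v}|\le c_v.\tag{4}$$
Then $|V_{M_v}|>2k-j$, and $v\in V_{M_v^*}$ by (i). Let $t$ be the number of distinct sets $\{M_v,M_v^*\}$ with $v$ good. We call these sets *classes*.

**Step 2: a rank count in dimension $n$.** For each distinct type $M_v$, choose $n$ vertices of $V_{M_v}$. Let $Z$ be the set of all chosen vertices, so $|Z|\le2nt\le4jt$.

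Order $V$ uniformly at random, and then move $Z$ to the front. Let $N^-(v)$ be the set of neighbours preceding $v$. Build $\Gamma$ one vertex at a time in this order. By submodularity, adding $v$ increases $\rho_n$ by at least $z_n(N^-(v))$. Since $\rho_n(\Gamma)\le nm$, we obtain
$$\sum_{v\notin Z}\big(z_n(N^-(v))-n\big)\le n|Z|\le8j^2t.\tag{5}$$

Let $v\notin Z$ be good. By (ii), it has at least $n$ neighbours in $Z$. The number of its other neighbours that precede it is uniformly distributed. Lemma 4 with $S'=N(v)\cap Z$ gives
$$\mathbb E\,z_n(N^-(v))-n\ge c_v/2.$$

Let $v\notin Z$ be bad, of degree $D\ge50j$. Moving $Z$ to the front only enlarges $N^-(v)$, so we may use the original uniform order. A random $i$-subset of $N(v)$ has rank $i$ for $i\le n$. For $i\geq n$, its expected rank is at least $n+j(i-n)/(D-n)$ by Lemma 4. Averaging over $0\le i\le D$ gives
$$\mathbb E\,z_n(N^-(v))-n\ \ge\ \frac{j(D+1-n)-n(n+1)}{2(D+1)}=\frac j2-\frac{3jn}{2(D+1)}\ \ge\ 0.44\,j.$$

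In both cases the expected summand in (5) is at least $0.44\,c_v$. Also $\sum_{v\in Z}c_v\le4j^2t$. Hence
$$\sum_{v\in V}c_v\le\Big(\frac8{0.44}+4\Big)j^2t\le22.2\,j^2t.\tag{6}$$
In particular $t\ge1$, since otherwise all vertices are bad and the left side is positive.

**Step 3: some class has a small boundary.** For a class $o=\{M,M^*\}$, define
$$U_o=\{v\text{ good}:M_v\in o\},\qquad W_o=V_M\cup V_{M^*},$$
$$X_o=W_o\setminus U_o,\qquad Y_o=V\setminus W_o.$$
We have $U_o\subseteq W_o$, and the sets $U_o$ partition the good vertices. By (4), $e(U_o,Y_o)\le\sum_{v\in U_o}c_v$.

At most $2t$ types occur in the classes. Choose $w\in\mathcal F$ and $\xi\in\mathbb R^j$ so that the vectors $a_M=M(w)^{\mathsf T}\xi$ are distinct for these types. For $u\in V_M$ we have $\langle a_M,p_u\rangle=\langle\xi,w_u\rangle$, so Lemma 7 applies. It gives $\sum_o|W_o|\le m+2jt$, that is,
$$\sum_o|X_o|\le\#\{\text{bad vertices}\}+2jt.$$
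Bad vertices have $c_v=j$, so (6) yields
$$\sum_o\big(j|X_o|+e(U_o,Y_o)\big)\le\sum_vc_v+2j^2t<25j^2t\le jkt.$$
Thus some class $o=\{M,M^*\}$ has $|X_o|<k$ and $e(U_o,Y_o)<jk$.

**Step 4: this class covers $V$.** We have $|U_o|>k-j\ge j$. So (R1), applied to $(U_o,X_o,Y_o)$, forces $|Y_o|<j$. A vertex of $Y_o$ would then have more than $2k-j\ge2j$ neighbours in $V_M\cup V_{M^*}$, and would lie in $W_o$ by (i). Hence $Y_o=\emptyset$. ∎

## 5. Proof of Theorem 1

**(a)** For $d=1$, condition (R1) implies that $G$ is connected, which suffices. So let $j=d+1\ge3$ and $k=25j$. Take the partition $V=A\sqcup B$ from Proposition 9. Let $F$ consist of all loops, and all edges of $G$ inside $A$ or inside $B$.

A $j$-flex of $G^\circ$ is also a flex of $G$, so it is given by a matrix $M$ as in Proposition 9. By (2), the matrix $Q=M+M^{\mathsf T}$ satisfies $p_u^{\mathsf T}Qp_v=0$ for all $uv\in F$.

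Put $\Delta=\lfloor(j+1)/4\rfloor\ge(j+1)/7$. Choose a maximal $F_0\subseteq F$ such that each vertex lies in at most $\Delta$ members of $F_0$. Let $X$ be the set of vertices lying in exactly $\Delta$ members. Every member of $F$ that avoids $X$ belongs to $F_0$.

If $|F_0|<\binom{j+1}2$, then $|X|\le2|F_0|/\Delta<7j$, and the partition $(A\setminus X,X,B\setminus X)$ violates (R2). So $|F_0|\ge\binom{j+1}2$. Lemma 8, applied to a subset of exactly that size, gives $Q=0$. The flex is therefore trivial, and (F1) shows that $G$ is $d$-rigid.

**(b)** Put $n=d+1$, so that $m\ge n\ge4k$. Let $(A,X,B)$ be a partition with $|X|\le k$ and $|A|\le|B|$. Then $|B|\ge3k/2$.

Suppose (R1) fails. Choose $A'\subseteq A$ and $B'\subseteq B$ of sizes $\min(|A|,k)$ and $k$. The vectors indexed by $A'\cup B'\cup X$ are linearly independent. So, among skew-symmetric matrices $T$ that kill every $p_x$ with $x\in X$, the values $p_b^{\mathsf T}Tp_a$ on $A'\times B'$ can be chosen freely.

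Since $e(A,B)<|A'||B'|$, some such $T$ has $p_b^{\mathsf T}Tp_a=0$ on all edges between $A$ and $B$, but not on all of $A'\times B'$. Put $w_u=Tp_u$ on $A$, and $w_u=0$ elsewhere. This is a nontrivial flex of $G^\circ$, contradicting (F1).

Suppose (R2) fails. Choose $B'\subseteq B$ of size $\lceil3k/2\rceil$. Among symmetric matrices $Q$ that kill every $p_x$ with $x\in X$, the $\binom{|B'|+1}2>k^2$ values $p_u^{\mathsf T}Qp_v$ with $u,v\in B'$ can be chosen freely.

So some such $Q$ vanishes on all edges and loops inside $A$ or inside $B$, but not on all pairs from $B'$. Put $w_u=Qp_u$ on $A$, $w_u=-Qp_u$ on $B$, and $w_u=0$ on $X$. This is again a nontrivial flex of $G^\circ$. ∎

## 6. Proof of Theorem 2

If $\operatorname{rob}^*(G)\ge25(d+2)$ with $d\geq1$, then $G$ has a $(d+1)$-rigid subgraph by Theorem 1. Together with (F3) and (1), this proves the first two inequalities.

### The parameter $\nu$

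Call a nonempty graph $H$ *$n$-stressed* if $H^\circ$ has, at a generic configuration in $\mathbb R^n$, a stress whose diagonal entries are all nonzero. Equivalently, deleting any single loop leaves $\rho_n(H^\circ)$ unchanged. Let $\nu(G)$ be the least $n\geq1$ such that $G$ has no $n$-stressed induced subgraph.

A positive semidefinite matrix is supported on the rows and columns where its diagonal is nonzero. So (F2) gives $\operatorname{mlt}(G)\le\nu(G)$.

To test a given $n$, repeatedly delete any vertex for which removing its loop from the current looped graph lowers $\rho_n$. Stresses extend by zero, so no vertex of an $n$-stressed induced subgraph is ever deleted. What remains at the end is either empty or $n$-stressed. Thus $\nu(G)\le m$ is found by polynomially many generic rank computations. By the Schwartz–Zippel lemma, these can be done at random integer configurations.

It remains to show that every $16k$-stressed graph has a $k$-robust subgraph. Taking $k=\operatorname{rob}^*(G)+1$ then gives the last inequality.

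### Finding a subgraph that satisfies (R1)

The following argument is in the spirit of Mader [M]. For $v\in W\subseteq V(H)$, let $b_W(v)$ be the number of neighbours of $v$ outside $W$. Put
$$\beta(W)=\sum_{v\in W}\min(3k,b_W(v)).$$

**Lemma 10.** If $H$ has minimum degree at least $10k$, then there is a set $W$ such that $|W|>7k$, $\beta(W)\le8k^2$, and $H[W]$ satisfies (R1).

*Proof.* Choose a smallest $W$ with $|W|\ge3k$ and $\beta(W)\le8k^2$. The whole vertex set is a candidate. Some $v\in W$ has $b_W(v)<3k$, so $|W|>7k$.

Suppose a partition $(A,X,B)$ of $W$ violates (R1), where $|A|\le|B|$. Then $A\ne\emptyset$, $|B|>3k$, and $e(A,B)<k\min(|A|,k)$.

If $|A|\ge3k$, then
$$\beta(A\cup X)+\beta(B\cup X)\le\beta(W)+2e(A,B)+6k|X|\le16k^2.$$
So one of $A\cup X$ and $B\cup X$ contradicts the minimality of $W$.

If $|A|<3k$, then each $v\in A$ has at least $3k$ neighbours outside $A\cup X$. So the vertices of $A$ contribute at least $3k|A|-e(A,B)$ to $\beta(W)$. Hence
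$$\beta(B\cup X)\le\beta(W)-3k|A|+2e(A,B)+|A||X|\le\beta(W),$$
which again contradicts minimality. ∎

### Verifying (R2)

Let $H$ be $n$-stressed, where $n=16k$, and let $\Omega$ be a stress with nonzero diagonal entries. Each row of $\Omega$ is a nonzero linear dependency among the generic vectors of a closed neighbourhood. So $H$ has minimum degree at least $n$. Take $W$ from Lemma 10, and suppose that a partition $(A,X,B)$ of $W$ violates (R2).

Let $X_1=\{v\in W:b_W(v)\ge3k\}$. Let $F$ consist of the edges and loops of $H^\circ$ that avoid $X\cup X_1$ and either lie inside $A$, lie inside $B$, or leave $W$. Then
$$|F|+3k|X_1|<k^2+\beta(W)\le9k^2.$$
While some vertex of $H$ lies in at least $3k$ members of $F$, add it to $X_1$ and delete those members from $F$. This does not increase the left side. At the end, $X'=X\cup X_1$ has fewer than $4k$ vertices, $|F|<9k^2$, and each vertex lies in fewer than $3k$ members of $F$.

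Choose $v\in W\setminus X'$. Its loop belongs to $F$. The quotient $\mathbb R^n/\operatorname{span}(p_x:x\in X')$ has dimension greater than $12k$, and the images of the other vectors $p_u$ are generic in it. Lemma 8, applied in this quotient, gives a symmetric matrix $Q$ such that:

- $Qp_x=0$ for all $x\in X'$;
- $p_v^{\mathsf T}Qp_v=1$;
- $p_u^{\mathsf T}Qp_{u'}=0$ for every other member $uu'$ of $F$.

Let $\sigma_u$ be $1$ on $A$, $-1$ on $B$, and $0$ elsewhere. Put $w_u=\sigma_uQp_u$. For a pair $uu'$, the left side of (2) equals $(\sigma_u+\sigma_{u'})\,p_u^{\mathsf T}Qp_{u'}$. This is $\pm2$ on the loop at $v$, and zero on every other edge and loop of $H^\circ$. Since $p\,\Omega=0$,
$$0=\sum_{u,u'}\Omega_{uu'}\big(\langle w_u,p_{u'}\rangle+\langle p_u,w_{u'}\rangle\big)=\pm2\,\Omega_{vv}.$$
This is a contradiction. So $H[W]$ is $k$-robust, and Theorem 2 follows. ∎

## 7. Proof of Theorem 3

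The idea is that adding a vertex with a random neighbourhood interpolates between adding a vertex of degree $d$ and coning.

Put $L(i,d)=di-\binom{d+1}2$. For a graph $H$ on $i>d$ vertices, define the nonnegative integers
$$\phi_d(H)=L(i,d)-r_d(H),\qquad \psi_d(H)=|E(H)|-r_d(H).$$

**Lemma 11.** Let $H$ have $i$ vertices, let $1\le d<t\le i$, and put $\theta=(t-d)/(i-d)$. Let $S$ be a uniformly random $t$-subset of $V(H)$. For both $f=\phi$ and $f=\psi$,
$$\mathbb E\,f_d(H+S)\le(1-\theta)f_d(H)+\theta f_{d-1}(H).$$

*Proof.* The function $S\mapsto r_d(H+S)-r_d(H)$ is a matroid rank function. It equals $d$ on $d$-sets. By (F4), it equals $r_{d-1}(H)+i-r_d(H)$ on $V(H)$. Lemma 4 gives
$$\mathbb E\,r_d(H+S)\ge(1-\theta)r_d(H)+\theta r_{d-1}(H)+t.$$
This proves the claim for $\psi$. For $\phi$, use also the identity
$$L(i+1,d)=(1-\theta)L(i,d)+\theta L(i,d-1)+t.\tag{7}$$
∎

**Reduction to fixed back-degrees.** By Chernoff's bound, with high probability every vertex $i+1$ of $G(m,q)$ has $qi\pm h$ neighbours in $\{1,\dots,i\}$, where $h=4\sqrt{qm\log m}=o(qm)$.

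Consider the model in which each vertex $i+1$ independently chooses a uniformly random set of exactly $t_i$ earlier neighbours. We can couple $G(m,q)$ to lie, with high probability, between the two instances
$$t_i=\max(0,\lceil qi-h\rceil)\qquad\text{and}\qquad t_i=\min(i,\lfloor qi+h\rfloor).$$
Both sequences are nondecreasing, with $0\le t_i\le i$ and $t_i=qi+o(qm)$ uniformly in $i$.

Fix either sequence. Let $G_i$ be the resulting graph on the first $i$ vertices. Its number of edges is deterministic and equals $e_i=qi^2/2+o(qm^2)$.

**A backward random walk.** Fix $d<m$ and put $D_m=d$. At index $i$, stop if $D_i=0$ or $D_i\ge t_{i-1}$. Otherwise set
$$D_{i-1}=\begin{cases}D_i-1&\text{with probability }\theta_i=\dfrac{t_{i-1}-D_i}{i-1-D_i},\\[2mm] D_i&\text{otherwise.}\end{cases}$$
The walk is independent of the graph. It keeps $D_i<i$, and it stops at some index $\tau\ge1$. Iterating Lemma 11 gives $\mathbb E f_d(G_m)\le\mathbb E f_{D_\tau}(G_\tau)$ for $f=\phi,\psi$.

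If $D_\tau=0$, then $\phi_{D_\tau}(G_\tau)=0$. If $D_\tau>0$, then each vertex of $G_\tau$ has at most $D_\tau$ earlier neighbours, so $\psi_{D_\tau}(G_\tau)=0$. Therefore
$$\mathbb E\,\phi_d(G_m)\le m^2\,\mathbb P(D_\tau>0),\qquad \mathbb E\,\psi_d(G_m)\le m^2\,\mathbb P(D_\tau=0).\tag{8}$$

By (7), $Y_i=e_i-L(i,D_i)$ is a martingale as $i$ decreases to $\tau$. Its increments are at most $m$ in absolute value. Its conditional variances sum to at most
$$\sum_i\theta_i(i-1-D_i)^2\le m\,e_m=O(qm^3).$$
Freedman's inequality [F] gives, for each fixed $\eta>0$,
$$\mathbb P\big(|Y_\tau-Y_m|\ge\eta qm^2\big)\le2e^{-\Omega(qm)}=o(m^{-2}).\tag{9}$$

If $D_\tau=0$, then $Y_\tau\ge0$. If $D_\tau>0$, then
$$L(\tau,D_\tau)\ge\tau D_\tau/2\ge\tau t_{\tau-1}/2,$$
so $Y_\tau\le o(qm^2)$.

**Conclusion.** Put $d^*=(1-\sqrt{1-q})m$, so that $qm/2\le d^*\le m$. Then
$$Y_m=(d^*-d)\Big(m-\frac{d+d^*}2\Big)+o(qm^2).$$
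Fix $0<\varepsilon<1$.

For $d=\lfloor(1-\varepsilon)d^*\rfloor$, we have $Y_m\ge(\varepsilon^2/4-o(1))qm^2$. By (8) and (9), $\mathbb E\,\phi_d(G_m)=o(1)$. So $G_m$ is $d$-rigid with high probability.

For $d=\lceil(1+\varepsilon)d^*\rceil<m$, we have $Y_m\le-(\varepsilon^2/8-o(1))qm^2$. Hence $\mathbb E\,\psi_d(G_m)=o(1)$, and $\operatorname{gcr}(G_m)\le d+1$ with high probability. If $d\ge m$, this bound is trivial.

Both bounds transfer to $G(m,q)$ through the coupling. Finally, (F3) and (1) give $\operatorname{rig}+1\le\operatorname{mlt}\le\operatorname{gcr}$. This proves Theorem 3. ∎

## 8. An exact result for dense graphs

Lemma 8 has one further consequence.

**Corollary 12.** Let $d<m$. If $G$ has at least $dm-\binom{d+1}2$ edges and its complement has maximum degree at most $(m-d)/4$, then $G$ is $d$-rigid.

*Proof.* The complement $F$ has at most $\binom{m-d}2$ edges. Take a generic $(m-d-1)\times m$ matrix $y$, and a $(d+1)\times m$ matrix $p$ of full rank with $py^{\mathsf T}=0$.

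For any flex $w$ of $G^\circ$ at $p$, the matrix $\mu=p^{\mathsf T}w+w^{\mathsf T}p$ is supported on $F$ and satisfies $y\mu y^{\mathsf T}=0$. Lemma 8 gives $\mu=0$, so $w$ is trivial. The rank of (2) is therefore as large as possible at $p$, and hence also at a generic configuration. ∎

Krivelevich, Lew and Michaeli [KLM2] conjectured that minimum degree at least
$$\max\{(m+d)/2-1,\ 2d-d(d+1)/m\}$$
implies $d$-rigidity. The second bound gives the required edge count, and says that the complement has maximum degree at most $(m-d)(m-d-1)/m$. So Corollary 12 proves their conjecture for all $d\ge3m/4-1$. It was known for $d\le m/29$ [JLV] and for certain complements of maximum degree two [HMN].

The corollary also proves the conjecture of Haslegrave, Michaeli and Nixon [HMN] that $\operatorname{rig}(G)=(1-o(1))m$ whenever the complement of $G$ has maximum degree $o(m)$.
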